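\documentclass[12pt, reqno, a4paper]{amsart}

\usepackage{amssymb, amsmath, amsthm, mathtools, enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\U}{\mathbb U}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
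\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Lim}{Lim}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Multiplicative functions along cubic fractional sequences]{Value distribution of multiplicative functions along cubic fractional sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11N64, 11N32, 11J71, 05D10}

\begin{abstract}
Let $R\in\Q(x)$ have a simple rational zero or pole, and suppose that its irrational zeros and poles are the roots of an irreducible cubic, as for $(x^3+2)/x$. We determine the limit points of every unimodular completely multiplicative function along the values of $R$: they fill either a coset of a finite subgroup of the unit circle or the whole circle. We also prove that these values form a set of multiplicative recurrence. For example, $ax^3+by^3=cxyz$ is partition regular with respect to each pair of variables. The results remain true with any number of quadratic factors in place of the cubic.
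\end{abstract}

\maketitle

\section{Introduction}

Let $\cM$ be the compact group of homomorphisms $f:\Q_{>0}\to\T$, that is, of unimodular completely multiplicative functions. Given a rational function $R$, one may ask which points of $\T$ are approached by $f(R(x))$. One may also ask whether the values of $R$ form a \textit{set of multiplicative recurrence}. This means that for every measure-preserving action $(T_n)$ of $(\N,\times)$ on a probability space $(X,\mu)$ and every set $A$ of positive measure, we have
\[
\mu(T_r^{-1}A\cap T_s^{-1}A)>0
\]
for some distinct $r,s\in\N$ whose ratio is a value of $R$.

Both questions are well understood in degree one, even for an integer variable. Klurman and Mangerel \cite{KM18} proved that the limit points of $f((n+1)/n)$ form a finite subgroup of $\T$ or all of $\T$. Building on \cite{DLMS23} and \cite{CMT25}, Leung and T\'afula \cite{LT25} decided when $\{(an+b)/(cn+d):n\in\N\}$ is multiplicatively recurrent. Leung \cite{Leu26} then established the same dichotomy along each of the recurrent sequences.

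In higher degree, with a rational variable $x=m/n$, the recurrence question was raised by Frantzikinakis, Klurman, and Moreira \cite[Section 1.6]{FKM25}. It governs the partition regularity of pairs in homogeneous equations. For instance, $R(x)=(x^2+1)/(2x)$ corresponds to Pythagorean pairs. The methods of \cite{FH17,FKM25,FKM24} treat functions $R$ whose factors are all linear, apart from at most one irreducible quadratic. They depend on a binary quadratic form being a norm form, and irreducible binary forms of higher degree are described in \cite[Section 2.2]{Fra24} as out of reach. Helfgott \cite{Hel05} proved that the Liouville function has mean zero along an irreducible cubic form. For a general $f$, however, averages along a polynomial can be dominated by the values of $f$ at very large primes (see \cite[Section 2]{Klu17}).

In this paper, we answer both questions in the presence of an irreducible cubic factor. Call $R\in\Q(x)$ \textit{admissible} if it has a simple zero or a simple pole in $\Q\cup\{\infty\}$, and is of one of the following two types.
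\begin{itemize}
\item \textit{Cubic type}: its irrational zeros and poles are the roots of one irreducible cubic.
\item \textit{Quadratic type}: all its zeros and poles have degree at most two over $\Q$.
\end{itemize}
The number and the multiplicities of the rational zeros and poles are otherwise unrestricted. For $x_0\in\R$, we write $\omega_{x_0}(g(x))$ for the set of limit points of $g(x)$ as $x\to x_0$ through $\Q\setminus\{x_0\}$, and we let $\mu_k\subset\T$ be the subgroup of order $k$.

\begin{theorem}\label{thm:main}
Let $R$ be admissible, and let $x_0\in\R$ satisfy $0<R(x_0)<\infty$.\footnote{The case $x_0=\infty$ follows by replacing $x$ with $1/x$.} Then for every $f\in\cM$, we have
\[
\omega_{x_0}\bigl(f(R(x))\bigr)=
\begin{cases}
R(x_0)^{i\tau}\mu_k & \text{if $f\cdot n^{-i\tau}$ has order $k\in\N$ for some $\tau\in\R$,}\\
\T & \text{otherwise.}
\end{cases}
\]
\end{theorem}

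When $R(x_0)=1$, this is the dichotomy of \cite{KM18,Leu26}. Theorem \ref{thm:main} shows, for example, that the Liouville function takes both signs infinitely often on the sextic form $mn(m+n)(m^3+2n^3)$ with $(m,n)=1$.

\begin{theorem}\label{thm:rec}
Let $R$ be admissible. Then its values form a set of multiplicative recurrence. More precisely, let $(T_n)$ be a measure-preserving action of $(\N,\times)$ on a probability space $(X,\mu)$, let $A\subseteq X$ be measurable, and let $\epsilon>0$. Then every real neighbourhood of a simple rational zero or pole of $R$ contains a rational $x$ such that $R(x)=r/s$ for distinct $r,s\in\N$, and
\[
\mu(T_r^{-1}A\cap T_s^{-1}A)>\mu(A)^2-\epsilon.
\]
\end{theorem}

The following is a cubic counterpart of the partition regularity of Pythagorean pairs.

\begin{corollary}\label{cor:folium}
Let $a,b,c\in\N$, and choose any two of the variables in the equation
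\[
ax^3+by^3=cxyz.
\]
For every finite colouring of $\N$, there is a solution in $\N$ in which these two variables are distinct and have the same colour.
\end{corollary}

Our method needs the simple zero or pole, so it does not cover $R(x)=x^3+2$. Nor does it treat a cubic together with a quadratic factor, irreducible factors of degree four or more, or an integer variable.

We now outline the proof. We give up on controlling $f$ at the values of the cubic, and construct many substitutions $x=x_e(t)$ for which
\[
R(x_e(t))=Y_e(t)\,Y'_e(t)\,S_e(t).
\]
Here $S_e$ has only linear and quadratic factors, while $Y_e$ and $Y_e'$ are powers of cubics indexed by a point and a line in the projective plane. The substitutions themselves are indexed by the incidences, which we arrange to be far more numerous than the points and lines. Apart from some explicit $f$, which are treated directly, the numbers $f(S_e(t))$ behave like independent random signs for a suitable random $t$. No choice of values at the points and lines can cancel them. The independence comes from a correlation estimate with arbitrarily many quadratic forms (Proposition \ref{prop:quad}), which we deduce from the Gowers uniformity theorem of \cite{FH17} by a second count of the same kind.

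Several ingredients have earlier sources. Substitutions that factor a polynomial go back to Schinzel (see \cite{BFMW20}), and multiplicative relations among rational translates of a cubic number appear in \cite{DD03}. The incidence relation is the one underlying Heath-Brown's bilinear sums \cite{HB01}, and our configuration is Elekes's grid for the Szemer\'edi--Trotter theorem. The link between roots of quadratic congruences and Farey fractions is the one used by Hooley \cite{Hoo63}. Playing a union bound against concentration is reminiscent of Tao's entropy decrement argument \cite{Tao16}. Averaging over prime powers is a form of the $Q$-trick of \cite{FKM25}, and the last step in the proof of Theorem \ref{thm:main} follows \cite{Leu26}.

\medskip
\noindent\textit{Notation.}
We extend each $f\in\cM$ to $\Q$ by $f(-r)=f(r)$ and $f(0)=0$. We let $\cA:=\{n^{i\tau}:\tau\in\R\}$, a Borel subset of $\cM$. The closed unit disc is $\U$, and $[D]:=\{1,\ldots,D\}$. We write $v_p$ for the $p$-adic valuation, and $p\,\|\,a$ if $v_p(a)=1$. The letter $w$ denotes a vector $(m,n)\in\Z^2$, and $\cS^*$ is the set of primitive vectors in $\cS\subseteq\Z^2$.

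\section{Pretentious number theory}

\begin{definition}[Pretentious function]
We call $f\in\cM$ \textit{pretentious} if
\[
\sum_p\frac{|f(p)-\chi(p)p^{i\tau}|^2}{p}<\infty
\]
for some primitive Dirichlet character $\chi$ and some $\tau\in\R$, and \textit{non-pretentious} otherwise.
\end{definition}

A pretentious function is a product of local characters. Write $\chi=\prod_p\chi_p$, where $\chi_p$ is a character of $\Z_p^\times$ that is trivial unless $p$ divides the conductor. For $j\in\Z$ and $u\in\Z_p^\times$, set
\[
z_p:=f(p)p^{-i\tau}\prod_{\ell\neq p}\overline{\chi_\ell(p)},\qquad
\psi_p(p^ju):=z_p^j\chi_p(u),
\]
where $\ell$ runs over primes, and set $\psi_\infty(r):=|r|^{i\tau}\chi(\operatorname{sgn}r)$. Then $\sum_p|1-z_p|^2/p<\infty$. Checking at $-1$ and at each prime gives
\begin{equation}\label{eq:local}
f(r)=\psi_\infty(r)\prod_p\psi_p(r)\qquad\text{for $r\in\Q^\times$.}
\end{equation}

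\begin{definition}[Function of finite type]
We say that $f\in\cM$ is of \textit{finite type} if it is pretentious and all but finitely many $\psi_p$ are trivial.
\end{definition}

\begin{definition}[Simple family]
A \textit{simple family} of modulus $W\in\N$ is a sequence of sets
\[
\cS_N=\{w\in\Z^2: w/N\in\Omega_{w\bmod W}\},
\]
where $\Omega_b\subset\R^2$ is a bounded semialgebraic set for each $b\in(\Z/W\Z)^2$.
\end{definition}

By M\"obius inversion, $|\cS_N^*|/N^2$ converges for every simple family. Suppose that the limit is positive and that $w\in\cS_N^*$ is uniformly random. Then for any finite set of primes $p\nmid W$, the residues $w\bmod p^2$ are asymptotically independent, and each is asymptotically uniform among the primitive residues.

The next lemma is our only deep input.

\begin{lemma}[Non-pretentious linear correlations]\label{lem:linear}
Let $f\in\cM$ be non-pretentious and let $(\cS_N)$ be a simple family. Let $L_1,\ldots,L_k$ be non-zero binary linear forms over $\Q$, and suppose that $L_1$ is proportional to none of the others. Then
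\[
\sum_{w\in\cS_N^*}f(L_1(w))\prod_{j=2}^kg_j(L_j(w))=o(N^2),
\]
uniformly over functions $g_j:\Q\to\U$.
\end{lemma}

\begin{proof}
By \cite[Proposition 2.4 and Theorem 2.5]{FH17}, we have $\|f\|_{U^s[N]}\to0$ for every $s\geq2$. We may clear denominators, and merge proportional forms among $L_2,\ldots,L_k$. The generalized von Neumann theorem \cite[Proposition 7.1]{GT10} then gives the estimate for the sum over any residue class in a box. Approximating the sets $\Omega_b$ by unions of boxes gives it for the sum over any simple family. Primitivity is detected by M\"obius inversion, in which the terms with $d>D$ contribute $O(N^2/D)$.
\end{proof}

For pretentious functions, we use a soft form of the concentration estimates in \cite{KMPT21,FKM24}.

\begin{lemma}[Concentration]\label{lem:conc}
Let $P\in\Z[m,n]$ be an irreducible form of degree at most two, and let $z_p\in\T$ satisfy $\sum_p|1-z_p|^2/p<\infty$. Then
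\[
\lim_{K\to\infty}\limsup_{N\to\infty}\min_{\zeta\in\T}\frac1{N^2}
\sum_{\substack{|w|\leq N\\P(w)\neq0}}\Bigl|\prod_{p>K}z_p^{v_p(P(w))}-\zeta\Bigr|=0.
\]
\end{lemma}

\begin{proof}
Let $p$ be large and $d\in\{p,p^2\}$. There are $O(N^2/d)$ vectors $|w|\leq N$ for which $P(w)$ is a non-zero multiple of $d$. This is clear if $P$ is linear. If $P$ is quadratic, these vectors lie in at most three lattices on which $d\mid P$, and every non-zero vector of such a lattice has length $\gg\sqrt d$.

Write $z_p=\exp(i\theta_p)$ with $|\theta_p|\leq\pi$. We may discard the $O(N^2/K)$ vectors with $p^2\mid P(w)$ for some $p>K$. The mean of $\sum_{p>N^{1/4}}|\theta_p|1_{p\mid P(w)}$ is
\[
\ll\sum_{N^{1/4}<p\ll N^2}\frac{|\theta_p|}p=o(1),
\]
by the Cauchy--Schwarz inequality. For distinct $p,p'\leq N^{1/4}$, the events $p\mid P(w)$ and $p'\mid P(w)$ have covariance $O(1/N)$. Hence $\sum_{K<p\leq N^{1/4}}\theta_p1_{p\mid P(w)}$ has variance $O(\sum_{p>K}\theta_p^2/p)+o(1)$, and the lemma follows.
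\end{proof}

\section{Preparation}

The first lemma says that many independent signs cannot be cancelled by functions of a few labels. It will be applied twice.

\begin{lemma}[Union bound]\label{lem:union}
Let $\cE$ be a set of size $E$, partitioned into blocks of size at most $B$. Let $v_1,\ldots,v_r$ be maps defined on $\cE$, and put $V:=\sum_i|v_i(\cE)|$. Let $(Z_e)_{e\in\cE}$ be random variables with values in $\U$ such that
\begin{equation}\label{eq:moments}
\bigl|\E\,Z_{e_1}\cdots Z_{e_V}\overline{Z_{e_{V+1}}\cdots Z_{e_{2V}}}\bigr|\leq E^{-2V}
\end{equation}
whenever some block contains exactly one term of the sequence $e_1,\ldots,e_{2V}$. Then
\[
\E\sup_{G_i:v_i(\cE)\to\U}\Bigl|\sum_{e\in\cE}Z_e\prod_{i=1}^rG_i(v_i(e))\Bigr|\ll_rB\sqrt{EV}.
\]
\end{lemma}

\begin{proof}
We may assume that $V\leq E$. The sum is linear in each $G_i$, and $\U$ lies in the convex hull of $\sqrt2\mu_4$. At the cost of a factor $2^{r/2}$, we may therefore restrict to the $4^V$ choices of $G_1,\ldots,G_r$ with values in $\mu_4$. A sequence not covered by \eqref{eq:moments} meets at most $V$ blocks, so the number of such sequences is at most
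\[
\binom EV(VB)^{2V}\leq(3B^2EV)^V.
\]
For each choice of the $G_i$, the $2V$-th moment of the sum is thus at most $(3B^2EV)^V+1$. Summing over the choices and applying H\"older's inequality proves the lemma.
\end{proof}

The second lemma trades the cubic for linear and quadratic factors.

\begin{lemma}[Case reduction]\label{lem:reduction}
Let $R$ be admissible of cubic type, let $I\subset\R$ be a non-empty open interval, and let $D\in\N$. There exist a set $\cE$ of size $D^4$, a non-degenerate compact interval $I'$, and for each $e\in\cE$ a number $t_e\in\Q$ and non-zero functions $x_e,Y_e,Y_e',S_e\in\Q(t)$, such that:
\begin{enumerate}[label={\rm(\alph*)}]
\item $R\circ x_e=Y_eY_e'S_e$, and $|\{Y_e:e\in\cE\}|+|\{Y_e':e\in\cE\}|\leq3D^3$;
\item all zeros and poles of $S_e$ have degree at most two over $\Q$;
\item $S_e$ has a simple zero or pole at $t_e$, while $S_{e'}(t_e)\neq0,\infty$ for $e'\neq e$;
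\item $R\circ x_e$ has a simple zero or pole at $0$;
\item $x_e(I')\subseteq I$, and $Y_e,Y_e',S_e$ have no zeros or poles in $I'$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a rational M\"obius transformation of $x$ and a shrinking of $I$, we may assume that the simple zero or pole is at $\infty$ and that
\[
R(x)=\kappa\,C(x)^a\prod_l(x-b_l)^{a_l},\qquad C(x)=x^3+c_1x+c_0,
\]
where $C$ is irreducible and $\kappa,b_l\in\Q$. Then $d:=3a+\sum_la_l=\pm1$. Let $\theta$ be a root of $C$, and let $\Nm$ be the norm from $\Q(\theta,t)$ to $\Q(t)$.

Suppose that $u\neq u'$ and $y,y'$ are rational numbers satisfying the incidence relation
\begin{equation}\label{eq:incidence}
y+y'+uu'=c_1.
\end{equation}
Put $\xi:=\theta^2+u\theta+y$ and $\eta:=\theta^2+u'\theta+y'$. Since $\theta^3=-c_1\theta-c_0$, we have
\[
(\xi+t)(\eta-t)=Q(t)-L(t)\theta,
\]
where
\begin{align*}
Q(t)&:=(y+t)(y'-t)-c_0(u+u'),\\
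L(t)&:=(u-u')\bigl(t+y+u'(u+u')\bigr)+C(u').
\end{align*}
Taking norms gives $L^3C(Q/L)=\Nm(\xi+t)\Nm(\eta-t)$, and hence
\begin{equation}\label{eq:factor}
R(Q/L)=\Nm(\xi+t)^a\cdot\Nm(\eta-t)^a\cdot\kappa L^{-d}\prod_l(Q-b_lL)^{a_l}.
\end{equation}

We first choose one solution of \eqref{eq:incidence}, namely $(u,u',y,y')=(A,-A,0,A^2+c_1)$ with $A\in\N$. It gives
\[
Q_*(t)=t(A^2+c_1-t),\qquad L_*(t)=2At+C(-A).
\]
The root of $L_*$ is $t_*=-C(-A)/(2A)\neq0$, and
\[
Q_*(t_*)=-\frac{C(A)C(-A)}{4A^2}\neq0.
\]
Fix $x_1\in I$. The polynomial $Q_*-x_1L_*$ has discriminant $A^4+O(A^3)$, so we may fix $A$ for which it has a real root. This root is not $t_*$. Therefore $Q_*/L_*$ maps some non-degenerate compact interval $I'$, containing neither $0$ nor $t_*$, into $I$.

Next we perturb this solution. Let $\cE:=[D]\times[D]\times[D^2]$, let $\delta>0$ be a small rational number, and put $\delta':=-\delta D\,C(-A)/C(A)$. For $e=(i,j,k)\in\cE$, take
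\begin{align*}
u&=A+i\delta,& y&=Ai\delta+k\delta\delta',\\
u'&=-A+j\delta',& y'&=A^2+c_1-Aj\delta'-(k+ij)\delta\delta'.
\end{align*}
These numbers satisfy \eqref{eq:incidence}. Let $Q_e,L_e$ be the resulting polynomials, put $x_e:=Q_e/L_e$, and let $Y_e,Y_e',S_e$ be the three factors in \eqref{eq:factor}. Then (b) is clear. Since $\xi$ depends only on $(i,k)$ and $\eta$ only on $(j,k+ij)$, we also have (a).

The root of $L_e$ is
\begin{align*}
t_e&=-y-u'(u+u')-\frac{C(u')}{u-u'}\\
&=t_*+\frac{i\delta\,C(-A)-j\delta'\,C(A)}{4A^2}+O(\delta^2)
=t_*+\frac{C(-A)}{4A^2}(i+Dj)\delta+O(\delta^2).
\end{align*}
For small $\delta$, different pairs $(i,j)$ thus give different roots. For fixed $(i,j)$, different values of $k$ give different roots too, since only $y$ changes in the first expression. Moreover, for all $e,e'$ and $l$, we have
\[
(Q_{e'}-b_lL_{e'})(t_e)\to Q_*(t_*)\neq0\qquad\text{as $\delta\to0$.}
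\]
Hence (c) holds for small $\delta$. For small $\delta$ we also have $t_e\neq0$ and $x_e(I')\subseteq I$, and (e) follows on shrinking $I'$. Finally, $x_e$ has a simple pole at $\infty$, so $R\circ x_e$ has a simple zero or pole there. Replacing $t$ by $1/t$ gives (d) and preserves the other properties.
\end{proof}

\section{Quadratic correlations}

The functions $S_e$ bring in many quadratic factors at once, so we need the following estimate. For a single quadratic form and multiplicative $G_i$, estimates of this kind are proved in \cite{FH17,FKM24}.

\begin{proposition}\label{prop:quad}
Let $f\in\cM$ be non-pretentious and let $(\cS_N)$ be a simple family. Let $L,P_1,\ldots,P_r\in\Z[m,n]$ be primitive irreducible forms with $\deg L=1$, $d_i:=\deg P_i\leq2$, and $P_i\neq\pm L$. Then
\[
\sum_{w\in\cS_N}f(L(w))\prod_{i=1}^rG_i(P_i(w))=o(N^2),
\]
uniformly over all functions $G_i:\Z\to\U$.
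\end{proposition}

We may assume that $r\geq1$. Sorting the vectors by the greatest common divisor of their coordinates, we see that it suffices to bound the sum over $\cS_N^*$. After a change of variables in $\mathrm{GL}_2(\Z)$, we may assume that $L(w)=n$. After removing a region of arbitrarily small area, we may also assume that
\begin{equation}\label{eq:sizes}
|n|\gg N\quad\text{and}\quad|P_i(w)|\gg N^{d_i}\qquad\text{for $w\in\cS_N$.}
\end{equation}
For a finite set $\cC\subset\Z^2$, write
\[
\Phi(\cC):=\sup_{G_1,\ldots,G_r}\Bigl|\sum_{w\in\cC}f(n)\prod_iG_i(P_i(w))\Bigr|,
\qquad V(\cC):=\sum_i|P_i(\cC)|.
\]

Let $W$ be the modulus of $(\cS_N)$, and let $\Delta_i$ be the discriminant of $P_i$ when $d_i=2$. Call a prime $p$ \textit{good} if $p\nmid W\prod_iP_i(1,0)$ and $p\equiv1\Mod{4\prod_{d_i=2}|\Delta_i|}$. Then $P_i(X,1)$ has $d_i$ simple roots modulo $p$. Fix a finite set $\cP$ of good primes, and put
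\[
M:=\prod_{p\in\cP}p,\qquad \cL:=\sum_{p\in\cP}\frac1p,\qquad
\rho:=\prod_{p\in\cP}\frac p{p+1}\asymp\exp(-\cL).
\]
We assume that $\cL\geq1$ and that $N$ is large in terms of $\cP$. In this section, the constants implied by $O$ and $\ll$ may depend on the forms and on the family, but not on $\cP$.

There are $O(\rho N^2)$ vectors $w\in\cS_N^*$ with $(n,M)=1$. Let $\cV_N$ consist of those for which each $P_i(w)$ is exactly divisible by at least $0.9\,d_i\cL$ primes of $\cP$. Conditionally on $(n,M)=1$, the events $p\,\|\,P_i(w)$ for $p\in\cP$ are asymptotically independent, with probabilities $d_i(p-1)/p^2$. By Chebyshev's inequality,
\begin{equation}\label{eq:atypical}
|\{w\in\cS_N^*:(n,M)=1\}\setminus\cV_N|\ll\rho N^2/\cL.
\end{equation}

For $w\in\cV_N$, choose $w^*=(m^*,n^*)\in\Z^2$ with $mn^*-nm^*=1$, and put $\alpha(w):=n^*/n$. Then $\alpha(w)\bmod1$ does not depend on the choice, and
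\begin{equation}\label{eq:wstar}
w^*=\alpha(w)\,w-(1/n,0).
\end{equation}
For $y\in\R/\Z$, define the \textit{window}
\[
\cC_y:=\bigl\{w\in\cV_N: M\alpha(w)\in y+[0,M/N^2]\Mod 1\bigr\}.
\]
Each vector of $\cV_N$ lies in $\cC_y$ for a set of $y$ of measure $M/N^2$, so
\begin{equation}\label{eq:points}
\frac{N^2}M\int_0^1|\cC_y|\,dy=|\cV_N|\ll\rho N^2.
\end{equation}
On average, the forms $P_i$ take far fewer values on a window than it has points.

\begin{lemma}[Few values in a window]\label{lem:few}
We have
\[
\frac{N^2}M\int_0^1V(\cC_y)\,dy\ll4^{-0.9\cL}N^2.
\]
\end{lemma}

\begin{proof}
Fix $i$. For $w\in\cV_N$, write
\[
P_i(Xw+Yw^*)=aX^{d_i}+bX^{d_i-1}Y+\cdots,\qquad\alpha_i(w):=\frac b{d_ia}.
\]
Thus $a=P_i(w)$, and $b$ is well defined modulo $d_ia$. By \eqref{eq:wstar} and Euler's identity, $b=d_ia\alpha(w)-n^{-1}\partial_mP_i(w)$. Hence \eqref{eq:sizes} gives
\begin{equation}\label{eq:close}
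\alpha_i(w)=\alpha(w)+O(N^{-2}).
\end{equation}

The pair $(a,b\bmod d_ia)$ satisfies $(a,b)=1$ if $d_i=1$, and $b^2\equiv\Delta_i\Mod{4a}$ if $d_i=2$. In either case, there are $O(N^2)$ pairs with this property and $0<|a|\ll N^{d_i}$. In the second case, this is the classical fact that the congruence has $O(1)$ roots on average over $a$, since $\Delta_i$ is not a square.

Suppose that $p\in\cP$ and $p\,\|\,a$. Adding a multiple of $d_ia/p$ to $b$ does not change $Mb/(d_ia)\bmod1$. Among the $p$ pairs obtained in this way, $p-1\geq4$ retain the property if $d_i=1$, and two retain it if $d_i=2$. By the Chinese remainder theorem and the definition of $\cV_N$, each value of
\[
\bigl(P_i(w),\ M\alpha_i(w)\bmod1\bigr)\qquad(w\in\cV_N)
\]
therefore arises from at least $4^{0.9\cL}$ pairs. So there are $O(4^{-0.9\cL}N^2)$ such values. By \eqref{eq:close}, each of them is attained on $\cC_y$ only for a set of $y$ of measure $O(M/N^2)$.
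\end{proof}

Next we show that the points of a window are bounded linear transforms of one another. We write $c(\gamma)$ for the lower left entry of a matrix $\gamma$, which acts on vectors regarded as columns.

\begin{lemma}[Shape of a window]\label{lem:shape}
There is a finite set $\cG\subset\mathrm{SL}_2(\Q)$, independent of $N$, such that $M\gamma$ is integral for all $\gamma\in\cG$ and the following holds. For $w\in\cV_N$ and $s\in[0,1]$, put
\[
\Gamma(w,s):=\Bigl\{\gamma\in\cG:\ \gamma w\in\cV_N,\ -\frac{N^2c(\gamma)}{L(w)L(\gamma w)}\in[-s,1-s]\Bigr\}.
\]
Then $\cC_y=\Gamma(w,s)w$ for $y=M\alpha(w)-sM/N^2$.
\end{lemma}

\begin{proof}
Let $w'=(m',n')\in\cV_N$. The matrices $\gamma\in\mathrm{SL}_2(\Q)$ with $M\gamma$ integral and $\gamma w=w'$ are exactly those given by
\[
\gamma w=w',\qquad\gamma w^*=w'^*-\lambda w'\qquad(\lambda\in M^{-1}\Z).
\]
For such a matrix, \eqref{eq:wstar} gives
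\[
\gamma(1,0)=(n/n',0)-n\bigl(\alpha(w')-\alpha(w)-\lambda\bigr)w',
\]
and in particular $\alpha(w')-\alpha(w)-\lambda=-c(\gamma)/(nn')$. Hence $w'\in\cC_y$ if and only if $-N^2c(\gamma)/(nn')\in[-s,1-s]$ for one of these matrices. In that case, \eqref{eq:sizes} shows that $\gamma(1,0)=O(1)$, and then that
\[
\gamma(0,1)=\frac{w'-m\gamma(1,0)}n=O(1).
\]
Only finitely many matrices with entries in $M^{-1}\Z$ obey these bounds.
\end{proof}

\begin{lemma}[Sifted correlations]\label{lem:sifted}
We have
\[
\limsup_{N\to\infty}\frac1{\rho N^2}\,\Phi\bigl(\{w\in\cS_N^*:(n,M)=1\}\bigr)\ll\frac1\cL.
\]
\end{lemma}

\begin{proof}
For large $N$ and every $w\in\cV_N$, distinct matrices in $\cG$ give distinct vectors $\gamma w$, and distinct forms $P_i\circ\gamma$ take distinct values at $w$. Indeed, a failure confines $w$ to finitely many lines through the origin, and these contain only finitely many primitive vectors.

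Fix $s\in[0,1]$ and $\Gamma\subseteq\cG$, and put $\cX_N:=\{w\in\cV_N:\Gamma(w,s)=\Gamma\}$. For primitive $w$, the conditions defining $\cX_N$ are congruences modulo $WM^3$ and semialgebraic conditions on $w/N$. So $\cX_N$ is the set of primitive vectors in a simple family. We claim that
\begin{equation}\label{eq:claim}
\sum_{w\in\cX_N}\Phi(\Gamma w)\ll\sum_{w\in\cX_N}\sqrt{|\Gamma w|\,V(\Gamma w)}+o(N^2).
\end{equation}
We may assume that $|\cX_N|/N^2$ tends to a positive limit.

Partition $\Gamma$ into blocks, placing two matrices in the same block if the forms $L\circ\gamma$ are proportional. The blocks have size $O(1)$. To see this, take $w\in\cX_N$ and $\gamma_1,\gamma_2$ in one block, and write $\gamma_jw=(m_j,n_j)$. Then
\[
\gamma_2\gamma_1^{-1}=\begin{pmatrix}\lambda^{-1}&\beta\\0&\lambda\end{pmatrix}
\quad\text{with}\quad\lambda,\lambda^{-1},\beta\in M^{-2}\Z.
\]
As $n_2=\lambda n_1$ and $(n_1n_2,M)=1$, we have $\lambda=\pm1$. As $\beta n_1=m_2\mp m_1$ is an integer, so is $\beta$, and $\beta=O(1)$ by \eqref{eq:sizes}.

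Now let $w\in\cX_N$ be uniformly random, and put $Z_\gamma:=f(L(\gamma w))$ and $v_i(\gamma):=P_i\circ\gamma$ for $\gamma\in\Gamma$. By Lemma \ref{lem:linear}, applied to $f$ or $\bar f$, condition \eqref{eq:moments} holds for large $N$. Lemma \ref{lem:union} then gives \eqref{eq:claim}.

Let $\Psi$ be any function on finite sets with $\Psi(\emptyset)=0$. Sharing $\Psi(\cC_y)$ equally among the points of $\cC_y$ and using Lemma \ref{lem:shape}, we obtain
\[
\frac{N^2}M\int_0^1\Psi(\cC_y)\,dy=\int_0^1\sum_{w\in\cV_N}\frac{\Psi(\Gamma(w,s)w)}{|\Gamma(w,s)|}\,ds.
\]
We use this identity for $\Psi=\Phi$ and for $\Psi(\cC)=\sqrt{|\cC|V(\cC)}$. Divide \eqref{eq:claim} by $|\Gamma|$, sum over the non-empty sets $\Gamma\subseteq\cG$, and integrate over $s$. By bounded convergence, we get
\[
\Phi(\cV_N)\leq\frac{N^2}M\int_0^1\Phi(\cC_y)\,dy
\ll\frac{N^2}M\int_0^1\sqrt{|\cC_y|\,V(\cC_y)}\,dy+o(N^2).
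\]
By the Cauchy--Schwarz inequality, \eqref{eq:points}, and Lemma \ref{lem:few}, the right-hand side is
\[
\ll\bigl(\rho\,4^{-0.9\cL}\bigr)^{1/2}N^2\ll\rho\exp(-\cL/10)N^2,
\]
because $0.9\log4>1.2$. Together with \eqref{eq:atypical}, this proves the lemma.
\end{proof}

It remains to remove the sifting condition, which we do by averaging over $\cP$.

\begin{proof}[Proof of Proposition \ref{prop:quad}]
Let $\cL_0\geq1$ and $H\in\N$. The sum of the reciprocals of the good primes diverges. We can therefore choose disjoint sets $\cP_1,\ldots,\cP_H$ of good primes, each with reciprocal sum in $[\cL_0,\cL_0+1]$. Let $M_h$ and $\rho_h$ be the corresponding quantities. On $\cS_N^*$, the events $(n,M_h)=1$ are asymptotically independent, with probabilities $\rho_h$. Hence
\[
\limsup_{N\to\infty}\frac1{N^2}\sum_{w\in\cS_N^*}\Bigl|1-\frac1H\sum_{h=1}^H\frac{1_{(n,M_h)=1}}{\rho_h}\Bigr|^2\ll\frac{\exp(\cL_0)}H.
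\]
Applying Lemma \ref{lem:sifted} to each $\cP_h$, we obtain
\[
\limsup_{N\to\infty}\frac{\Phi(\cS_N^*)}{N^2}\ll\frac1{\cL_0}+\Bigl(\frac{\exp(\cL_0)}H\Bigr)^{1/2}.
\]
Let $H\to\infty$ and then $\cL_0\to\infty$.
\end{proof}

\section{Fourier flatness}

Let $R$ be admissible. For a finitely supported probability measure $\nu$ on $\Q$ that avoids the zeros and poles of $R$, write
\[
\widehat\nu(f):=\int f(R(x))\,d\nu(x)\qquad\text{for $f\in\cM$.}
\]
We show that $\widehat\nu$ can be made small away from the Archimedean characters, with $\nu$ supported in any given interval.

\begin{proposition}\label{prop:flat}
Let $I\subset\R$ be a non-empty open interval containing no zero or pole of $R$. Let $\sigma$ be a finite Borel measure on $\cM\setminus\cA$, and let $\epsilon>0$. Then there is a finitely supported probability measure $\nu$ on $I\cap\Q$ such that
\[
\int|\widehat\nu(f)|\,d\sigma(f)<\epsilon.
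\]
\end{proposition}

If $R$ is of cubic type, fix $D\in\N$ and take the data provided by Lemma \ref{lem:reduction}. If $R$ is of quadratic type, take $\cE=\{1\}$, and let $x_1$ be a rational M\"obius transformation sending $0$ to a simple zero or pole of $R$. Put $S_1=R\circ x_1$, $Y_1=Y_1'=1$, and $t_1=0$, and choose $I'$ with $x_1(I')\subseteq I$. Properties (b)--(e) of Lemma \ref{lem:reduction} hold in both cases.

We now construct a random rational number $t$, depending on four large parameters $K,K',J,N$. We assume that every $t_e$ is $p$-integral for $p>K$. For each prime $p\leq K'$, choose independently and uniformly
\[
j_p\in(J,2J]\cap\Z,\qquad u_p\in[p^J]\setminus p\Z,\qquad e_p\in\cE.
\]
Put $c_p:=0$ if $p\leq K$, and $c_p:=t_{e_p}$ if $K<p\leq K'$. Given these choices, let $(m,n)$ be uniformly distributed among the integer pairs satisfying
\[
N<n\leq2N,\qquad m/n\in I',\qquad
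(m,n)\equiv(c_p+p^{j_p}u_p,\,1)\Mod{p^{3J}}\quad\text{for all $p\leq K'$,}
\]
and set $t:=m/n$. Thus $t$ is close to $0$ at the small primes, and close to a random point $t_e$ at each of the larger ones. We abbreviate
\[
\Lim:=\limsup_{K\to\infty}\,\limsup_{K'\to\infty}\,\limsup_{J\to\infty}\,\limsup_{N\to\infty}.
\]

\begin{lemma}[Dichotomy]\label{lem:dichotomy}
Let $f\in\cM\setminus\cA$.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $f$ is of finite type, then $\Lim|\E f(R(x_e(t)))|=0$ for every $e\in\cE$.
\item If $f$ is not of finite type, then $\Lim|\E f(S(t))|=0$ for every product $S=\prod_eS_e^{k_e}$ with integer exponents in which some $k_e$ equals $\pm1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take $K$ so large that $\psi_p$ is trivial for $p>K$. By Lemma \ref{lem:reduction}(d), the function $R(x_e(t))$ equals $\kappa t^{\pm1}(1+O(t))$ near $0$, for some $\kappa\in\Q^\times$. Each $\psi_p$ is locally constant, so for large $J$ we have
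\[
\psi_p(R(x_e(t)))=\psi_p(\kappa)\,\psi_p(p^{j_p}u_p)^{\pm1}\qquad\text{for all $p\leq K$.}
\]
These factors are independent of one another and, as $N\to\infty$, of the position of $t$ in $I'$. Since $f\notin\cA$, some $\psi_p$ is non-trivial, and the corresponding factor has mean tending to $0$ as $J\to\infty$. The claim follows from \eqref{eq:local}.

(b) Fix $e$ with $k_e=\pm1$. By Lemma \ref{lem:reduction}(b) and (c), we can write
\[
S(m/n)=\kappa\,L(m,n)^{\pm1}\prod_iP_i(m,n)^{h_i},
\]
where $L$ is a primitive linear form vanishing at $(t_e,1)$, and the $P_i\neq\pm L$ are primitive irreducible forms of degree at most two.

Suppose first that $f$ is non-pretentious. For each of the finitely many choices of $(j_p,u_p,e_p)_{p\leq K'}$, the pairs $(m,n)$ form a simple family of positive density. Proposition \ref{prop:quad}, applied to $f$ or $\bar f$, gives $\E f(S(t))\to0$ as $N\to\infty$.

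Now suppose that $f$ is pretentious, and fix $K,K',J$. The probability of any single pair $(m,n)$ is $O(N^{-2})$. Hence Lemma \ref{lem:conc}, applied to $L$ and to each $P_i$, gives constants $\zeta_{K'',N}\in\T$ such that
\[
\lim_{K''\to\infty}\limsup_{N\to\infty}\E\Bigl|\prod_{p>K''}\psi_p(S(t))-\zeta_{K'',N}\Bigr|=0.
\]
For fixed $K''>K'$, the joint law of $t\in\R$ and $(m,n)\in\prod_{p\leq K''}\Z_p^2$ converges as $N\to\infty$ to a product of absolutely continuous measures, one for each place. Each of the remaining factors in \eqref{eq:local} is bounded, depends on one place only, and is continuous almost everywhere. It follows that
\begin{equation}\label{eq:product}
\limsup_{N\to\infty}|\E f(S(t))|\leq\prod_{K<p\leq K'}|\E\psi_p(S(t))|.
\end{equation}

Let $K$ be large and $K<p\leq K'$. Then $\chi_p$ is trivial. By Lemma \ref{lem:reduction}(c), we have $v_p(S_{e_p}(t))=\pm j_p$, while $v_p(S_{e'}(t))=0$ for $e'\neq e_p$. On the event $e_p=e$, we therefore have $\psi_p(S(t))=z_p^{\pm j_p}$, with a fixed sign. If $z_p\neq1$, this gives
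\[
\limsup_{J\to\infty}|\E\psi_p(S(t))|\leq1-\frac1{|\cE|}.
\]
Since $f$ is not of finite type, there are infinitely many primes with $z_p\neq1$. Letting $J\to\infty$ and then $K'\to\infty$ in \eqref{eq:product} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
Let $\nu$ be the law of $x_e(t)$, where $e\in\cE$ is uniformly random and independent of $t$. It is finitely supported on $I\cap\Q$. Fix $f\in\cM\setminus\cA$.

If $f$ is of finite type, or if $R$ is of quadratic type, then Lemma \ref{lem:dichotomy} gives $\Lim|\widehat\nu(f)|=0$. In the remaining case, Lemma \ref{lem:reduction}(a) gives
\[
\widehat\nu(f)=\frac1{D^4}\,\E\sum_{e\in\cE}f(S_e(t))\,f(Y_e(t))\,f(Y_e'(t)).
\]
We apply Lemma \ref{lem:union} with blocks of size one, and with
\[
Z_e=f(S_e(t)),\qquad v_1(e)=Y_e,\qquad v_2(e)=Y_e'.
\]
Here $E=D^4$ and $V\leq3D^3$. Each of the finitely many moments in \eqref{eq:moments} has the form treated in Lemma \ref{lem:dichotomy}(b). Hence
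\[
\Lim|\widehat\nu(f)|\ll D^{-1/2},
\]
with an absolute implied constant.

The functions $|\widehat\nu|$ are continuous on $\cM$ and bounded by $1$. Four applications of Fatou's lemma therefore show that $\Lim\int|\widehat\nu|\,d\sigma$ is zero if $R$ is of quadratic type, and is $O(D^{-1/2}\sigma(\cM\setminus\cA))$ if $R$ is of cubic type. It remains to take $D$ large and to choose $K,K',J,N$ in turn.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: Infinite order}

Suppose that $f\cdot n^{-i\tau}$ has infinite order for every $\tau\in\R$. Then $f^h\notin\cA$ for all $h\in\N$, since $f^h=n^{i\tau}$ would give $(f\cdot n^{-i\tau/h})^h=1$.

Let $I=(x_0,x_0+\eta)$, with $\eta>0$ so small that $0<R<\infty$ on $I$, and let $H\in\N$. Apply Proposition \ref{prop:flat} with $\sigma=\sum_{h\leq H}\delta_{f^h}$ and $\epsilon=1/H$. By the Erd\H os--Tur\'an inequality, the image of $\nu$ under $x\mapsto f(R(x))$ has discrepancy
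\[
\ll\frac1H+\sum_{h=1}^H\frac{|\widehat\nu(f^h)|}h\ll\frac1H.
\]
As $H$ is arbitrary, the values $f(R(x))$ with $x\in I\cap\Q$ are dense in $\T$. This holds for every small $\eta$, so $\omega_{x_0}(f(R(x)))=\T$. \qed

\section{Proof of Theorem \ref{thm:main}: Finite order}

Suppose that $g:=f\cdot n^{-i\tau}$ has order $k$. Near $x_0$, we have $f(R(x))=R(x)^{i\tau}g(R(x))$, where $g$ takes values in $\mu_k$ and $R(x)^{i\tau}\to R(x_0)^{i\tau}$. It suffices to show that $g(R(x))$ takes every value in $\mu_k$ on each interval $I$ as above.

The only element of $\cA$ of finite order is $1$, so $g^h\notin\cA$ for $1\leq h<k$. Apply Proposition \ref{prop:flat} with $\sigma=\sum_{1\leq h<k}\delta_{g^h}$ and $\epsilon=1/2$. For every $\zeta\in\mu_k$, we obtain
\[
\nu(\{x:g(R(x))=\zeta\})=\frac1k\sum_{h=0}^{k-1}\widehat\nu(g^h)\zeta^{-h},
\]
which is at least $1/(2k)$. \qed

\section{Proof of Theorem \ref{thm:rec} and Corollary \ref{cor:folium}}

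\begin{proof}[Proof of Theorem \ref{thm:rec}]
By the Bochner--Herglotz theorem (see \cite[Section 2.1]{FKM25}), there is a finite Borel measure $\sigma$ on $\cM$ with $\sigma(\{1\})\geq\mu(A)^2$ and
\[
\mu(T_r^{-1}A\cap T_s^{-1}A)=\int f(r/s)\,d\sigma(f)\qquad\text{for $r,s\in\N$.}
\]
We identify $\cA$ with $\R$. On one side of the given simple zero or pole, and within the given neighbourhood, $\log R$ takes every value in some open half-line not containing $0$.

Choose $\lambda>0$ such that $\sigma$ has no atom at any non-zero multiple of $2\pi/\lambda$. Let $u_1,\ldots,u_H$ be an arithmetic progression of difference $\lambda$ in the half-line. By dominated convergence, for large $H$ we have
\[
\int_{\cA\setminus\{1\}}\Bigl|\frac1H\sum_{h=1}^H\exp(i\tau u_h)\Bigr|\,d\sigma(\tau)<\frac\epsilon3.
\]
For each $h$, choose an open interval $I_h$ in the neighbourhood, around a point where $\log R=u_h$. We take it so short that $R\in(0,\infty)\setminus\{1\}$ on $I_h$ and
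\[
\int_\cA\sup_{x\in I_h}|R(x)^{i\tau}-\exp(i\tau u_h)|\,d\sigma(\tau)<\frac\epsilon3.
\]
Proposition \ref{prop:flat} gives a measure $\nu_h$ on $I_h\cap\Q$ with $\int_{\cM\setminus\cA}|\widehat{\nu_h}|\,d\sigma<\epsilon/3$. For $\nu:=H^{-1}\sum_h\nu_h$, we conclude that
\[
\iint f(R(x))\,d\sigma(f)\,d\nu(x)>\sigma(\{1\})-\epsilon\geq\mu(A)^2-\epsilon.
\]
Hence some $x$ in the support of $\nu$ has the required properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:folium}]
Put $R(t):=(a+bt^3)/(ct)$. For all positive $x$ and $t$, the triple $(x,xt,xR(t))$ solves the equation. The function $R$ is admissible and has a simple pole at $0$, near which it is positive only for $t>0$.

Some colour class $\Lambda$ has positive upper density along a multiplicative F\o lner sequence. Theorem \ref{thm:rec} and the Furstenberg correspondence principle (see \cite[Section 2]{DLMS23}) give a rational $t>0$ with $R(t)=r/s\neq1$, such that the set
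\[
\{k\in\N:kr,ks\in\Lambda\}
\]
has positive upper multiplicative density. The multiples of any fixed integer have multiplicative density one, so we can choose $k$ in this set with $kt\in\N$. Then $(x,y,z)=(ks,kst,kr)$ is a solution in which $x$ and $z$ are distinct elements of $\Lambda$.

The pair $y,z$ follows by symmetry. For the pair $x,y$, apply the same argument to the admissible function $t$ in place of $R(t)$, and choose $k$ with $kR(t)\in\N$.
\end{proof}

\begin{thebibliography}{BFMW20}

\bibitem[BFMW20]{BFMW20}
J. Bober, D. Fretwell, G. Martin, and T. D. Wooley. \emph{Smooth values of polynomials}. J. Aust. Math. Soc. 108 (2020), 245--261.

\bibitem[CMT25]{CMT25}
D. Charamaras, A. Mountakis, and K. Tsinas. \emph{On multiplicative recurrence along linear patterns}. J. Lond. Math. Soc. (2) 112 (2025), Paper No. e70292.

\bibitem[DD03]{DD03}
P. Drungilas and A. Dubickas. \emph{Multiplicative dependence of shifted algebraic numbers}. Colloq. Math. 96 (2003), 75--81.

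\bibitem[DLMS23]{DLMS23}
S. Donoso, A. N. Le, J. Moreira, and W. Sun. \emph{Additive averages of multiplicative correlation sequences and applications}. J. Anal. Math. 149 (2023), 719--761.

\bibitem[FH17]{FH17}
N. Frantzikinakis and B. Host. \emph{Higher order Fourier analysis of multiplicative functions and applications}. J. Amer. Math. Soc. 30 (2017), 67--157.

\bibitem[FKM24]{FKM24}
N. Frantzikinakis, O. Klurman, and J. Moreira. \emph{Partition regularity of generalized Pythagorean pairs}. arXiv:2407.08360.

\bibitem[FKM25]{FKM25}
N. Frantzikinakis, O. Klurman, and J. Moreira. \emph{Partition regularity of Pythagorean pairs}. Forum Math. Pi 13 (2025), Paper No. e5.

\bibitem[Fra24]{Fra24}
N. Frantzikinakis. \emph{Partition regularity of homogeneous quadratics: current trends and challenges}. arXiv:2411.17523.

\bibitem[GT10]{GT10}
B. Green and T. Tao. \emph{Linear equations in primes}. Ann. of Math. (2) 171 (2010), 1753--1850.

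\bibitem[HB01]{HB01}
D. R. Heath-Brown. \emph{Primes represented by $x^3+2y^3$}. Acta Math. 186 (2001), 1--84.

\bibitem[Hel05]{Hel05}
H. A. Helfgott. \emph{The parity problem for irreducible cubic forms}. arXiv:math/0501177.

\bibitem[Hoo63]{Hoo63}
C. Hooley. \emph{On the number of divisors of quadratic polynomials}. Acta Math. 110 (1963), 97--114.

\bibitem[Klu17]{Klu17}
O. Klurman. \emph{Correlations of multiplicative functions and applications}. Compos. Math. 153 (2017), 1622--1657.

\bibitem[KM18]{KM18}
O. Klurman and A. P. Mangerel. \emph{Rigidity theorems for multiplicative functions}. Math. Ann. 372 (2018), 651--697.

\bibitem[KMPT21]{KMPT21}
O. Klurman, A. P. Mangerel, C. Pohoata, and J. Ter\"av\"ainen. \emph{Multiplicative functions that are close to their mean}. Trans. Amer. Math. Soc. 374 (2021), 7967--7990.

\bibitem[Leu26]{Leu26}
S.-K. Leung. \emph{Value distribution of multiplicative functions along linear fractional sequences}. arXiv:2608.27418.

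\bibitem[LT25]{LT25}
S.-K. Leung and C. T\'afula. \emph{Multiplicative recurrence of M\"obius transformations}. arXiv:2409.12936.

\bibitem[Tao16]{Tao16}
T. Tao. \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}. Forum Math. Pi 4 (2016), e8.

\end{thebibliography}

\end{document}
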